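\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\def\epsilon{\varepsilon}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cY{\mathcal{Y}}
\def\sU{\mathsf{U}}
\def\sS{\mathsf{S}}
\def\sC{\mathsf{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Hausdorff dimension of the failure of weak mixing]{Hausdorff dimension of the failure of weak mixing in effective genus two}
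\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak mixing is typical for interval exchange transformations, linear involutions and translation flows. We determine the size of the exceptional set in every orbit closure of effective genus two. This class includes the strata $\cH(2)$ and $\cH(1,1)$ and all Teichm\"uller curves with quadratic trace field. The surfaces whose vertical flow is not topologically weakly mixing form a set of Hausdorff codimension
\[
\kappa=\tfrac12-\sqrt{\tfrac14-\lambda_0},
\]
where $\lambda_0$ is the bottom of the spectrum of a Laplacian attached to the Kontsevich--Zorich cocycle. Moreover $0<\lambda_0\le\theta/4$, where $\theta<1$ is a Lyapunov exponent, so $\kappa$ is always below the value $1/2$ that governs unique ergodicity. In particular, the non-weakly mixing directions of the billiard in the regular pentagon have dimension greater than $0.908$, and the non-weakly mixing symmetric exchanges of four intervals have dimension greater than $2.908$.
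\end{abstract}

\maketitle

\section{Introduction}

Almost every interval exchange transformation with an irreducible permutation other than a rotation is weakly mixing. After the work of Veech \cite{Vee84}, this was proved in the topological sense by Nogueira and Rudolph \cite{NR97} and in the measure-theoretic sense by Avila and Forni \cite{AF07}. Weak mixing in almost every direction was then established for non-arithmetic Veech surfaces by Avila and Delecroix \cite{AD16}, and for all translation surfaces without a circle factor by Arana-Herrera, Chaika and Forni \cite{AHCF24}. For linear involutions, Arbul\'u, Espinoza and Maass \cite{AEM26} show that in certain hyperelliptic Rauzy classes the parameters with a non-trivial continuous eigenvalue form a null set; see also \cite{Gor25}.

These theorems leave open how large the exceptional set is. For unique ergodicity the answer is governed by the number $1/2$. Masur proved that the non-uniquely ergodic directions of a translation surface have Hausdorff dimension at most $1/2$ \cite{Mas92}, and the non-uniquely ergodic symmetric exchanges of $d\ge4$ intervals have codimension exactly $1/2$ \cite{AC15,CM20}. Less is known for weak mixing. The non-weakly mixing interval exchanges have positive codimension \cite{AL18}. On a non-arithmetic Veech surface the non-weakly mixing directions have dimension less than one, and this dimension is positive when the trace field is quadratic \cite{AD16}. For permutations of type W, that is, those for which $(1,\dots,1)$ is not in the image of the intersection matrix, the codimension is at least $1/2$, with equality for the symmetric permutation on an odd number $d\ge5$ of letters \cite{AAE+21}. In this last case the exceptional parameters come from Teichm\"uller geodesics that diverge on average.

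In this article we compute the dimension in the first situation where eigenvalues are produced by the hyperbolicity of the renormalization cocycle. Let $\cM$ be an $\SL(2,\RR)$-orbit closure of translation surfaces $(X,\omega)$ of area one. Let $V$ be the smallest flat subbundle of $H^1(X;\RR)$ over $\cM$ that is defined over $\QQ$ and contains $[\re\omega]$ and $[\im\omega]$. We say that $\cM$ has \emph{effective genus two} if $\dim V=4$. The symplectic complement $W$ of these two classes in $V$ is then a plane, on which the Kontsevich--Zorich cocycle has exponents $\pm\theta$ with $0<\theta<1$.

The Euclidean norms on $W$ compatible with its area form make up a hyperbolic plane. These planes form a bundle $\cY\to\cM$, on which $\SL(2,\RR)$ acts by parallel transport, preserving an infinite measure $\nu$. We define
\[
\lambda_0=\inf_\phi\frac{\int|\nabla\phi|^2\,d\nu}{\int\phi^2\,d\nu}.
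\]
Here $\phi$ ranges over the non-zero smooth compactly supported $\mathrm{SO}(2)$-invariant functions on $\cY$, and $\nabla$ is the gradient along Teichm\"uller discs, normalized to have curvature $-1$.

An \emph{unstable leaf} of $\cM$ is obtained by varying $[\re\omega]$ while keeping $[\im\omega]$ fixed. We prove the following.

\begin{thm}\label{thm:main}
Let $\cM$ be an orbit closure of effective genus two, and let $\cE\subseteq\cM$ be the set of surfaces whose vertical flow has a non-constant continuous eigenfunction. Then $0<\lambda_0\le\theta/4$, and the Hausdorff codimension of $\cE$ in $\cM$ is equal to
\[
\kappa=\frac12-\sqrt{\frac14-\lambda_0}\ \le\ \frac{1-\sqrt{1-\theta}}{2}\ <\ \frac12 .
\]
Moreover, in every non-empty open subset of every unstable leaf, the surfaces of $\cE$ with a bounded forward Teichm\"uller geodesic form a set of Hausdorff codimension at most $\kappa$.
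\end{thm}

The surfaces in the last assertion have uniquely ergodic vertical flows, by Masur's criterion \cite{Mas92}. The table below lists some values of $\theta$, taken from \cite{Bai07,CM14}. Each row also applies to the non-arithmetic Teichm\"uller curves contained in the given locus.

\begin{table}[ht]
\begin{tabular}{|c|c|c|c|}
\hline
Locus & Regular polygons & $\theta$ & $1-\kappa$\\
\hline
$\cH(2)$ & pentagon, octagon & $1/3$ & $>0.908$\\
$\cH(1,1)$ & decagon & $1/2$ & $>0.853$\\
Prym locus in $\cH(4)$ & & $1/5$ & $>0.947$\\
Prym locus in $\cH(6)$ & & $1/7$ & $>0.962$\\
\hline
\end{tabular}
\vskip0.5em
\caption{Some orbit closures of effective genus two.}
\end{table}

\begin{cor}\label{cor:veech}
On a Veech surface with quadratic trace field, the directions in which the flow is not measure-theoretically weakly mixing form a set of Hausdorff dimension exactly
\[
\frac12+\sqrt{\frac14-\lambda_0}\ \ge\ \frac{1+\sqrt{1-\theta}}2 .
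\]
\end{cor}

\begin{cor}\label{cor:iet}
Let $\pi$ be either an irreducible permutation of genus two that is not of type W, or an irreducible generalized permutation on five letters all of whose singularities have odd order. Consider the normalized length vectors for which the interval exchange, or the linear involution, is uniquely ergodic and its natural symbolic coding has an irrational continuous eigenvalue. They form a set of Hausdorff codimension less than $0.147$. The codimension is less than $0.092$ for the permutation $(4\,3\,2\,1)$ and for all these generalized permutations.
\end{cor}

Thus the non-weakly mixing symmetric exchanges of four intervals have dimension greater than $2.908$, while the non-uniquely ergodic ones have dimension $2.5$. The corollary also covers the Rauzy classes of the generalized permutations $\sigma_{2,0}$ and $\sigma_{0,2}$ of \cite{AEM26}. We do not prove that the bound $\kappa$ is sharp on each individual unstable leaf. Outside Teichm\"uller curves, our upper bound on the dimension concerns continuous eigenfunctions only.

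The formula for $\kappa$ has the form of the Elstrodt--Patterson--Sullivan formula \cite{Sul87}. To prove it, we use that a continuous eigenvalue corresponds to an integer class whose component in $W$ is contracted by the cocycle. At times when this component is shorter than ever before, the Hodge norm lies in a region of the fibre of $\cY$ of polynomial area. An $L^2$ estimate then bounds the dimension from above. In the other direction, a random walk on Teichm\"uller discs gives many geodesics along which the cocycle on $W$ is bounded, in the spirit of Bishop and Jones \cite{BJ97}. We concatenate long pieces of them with short pieces that contract a given class. The use of Salem elements for this contraction comes from Avila and Delecroix \cite{AD16}. The way we iterate it follows the recurrent compact sets of Moreira and Yoccoz \cite{MY01}, and the final count is modelled on the formula of Ledrappier and Young \cite{LY85}.

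Section~\ref{sec:background} contains the background and the estimates for $\lambda_0$. Section~\ref{sec:eigenvalues} describes continuous eigenvalues and bounds the dimension of $\cE$ from above. Section~\ref{sec:bounded} constructs geodesics with bounded cocycle. Section~\ref{sec:proof} completes the proofs of Theorem~\ref{thm:main} and its corollaries.

\section{Orbit closures of effective genus two}\label{sec:background}

\subsection{Period coordinates}
Put $G=\SL(2,\RR)$, $K=\mathrm{SO}(2)$,
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},
\]
so that $g_th_s=h_{se^{2t}}g_t$. We write $X$ for $(X,\omega)$ and $\Sigma$ for its set of zeros and marked points. The letters $c$ and $C$ denote positive constants that may change from line to line.

By \cite{EM18,EMM15}, in the coordinates $x=[\re\omega]$ and $y=[\im\omega]$ the orbit closure $\cM$ is locally
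\[
\{(x,y)\in E\times E\colon\langle x,y\rangle=1\},
\]
where $E\subseteq H^1(X,\Sigma;\RR)$ is a linear subspace and $\langle\cdot,\cdot\rangle$ is the intersection form. We put $n=\dim E$. Thus $\cM$ has dimension $2n-1$ and its unstable leaves have dimension $n-1$. Parallel transport preserves a Lebesgue measure on $E$, which induces an ergodic $G$-invariant probability measure $\mu$ on $\cM$. We have $h_s(x,y)=(x+sy,y)$.

We replace $\cM$ by a connected finite cover of its normalization which is a manifold and on which the points of $\Sigma$ are labelled. This changes neither the dimensions nor $\lambda_0$. Parallel transport is then trivial on the kernel of the projection $p\colon E\to H^1(X;\RR)$. We omit $p$ from the notation when no confusion can arise.

The bundle $V$ is the symplectically orthogonal sum of the Galois conjugates of $p(E)$ \cite{Wri14}. From now on $\dim V=4$, so that $V=\RR x\oplus\RR y\oplus W$. There are two cases.
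\begin{itemize}
\item \emph{Rank two:} $V=p(E)$.
\item \emph{Rank one:} $p(E)=\RR x\oplus\RR y$ is flat and defined over a real quadratic field, and $W$ is its Galois conjugate.
\end{itemize}

\subsection{The Hodge norm}
Given $X\in\cM$ and $v\in H^1(X;\RR)$, let $\|v\|_t$ be the Hodge norm of the parallel transport of $v$ to $g_tX$. The function $t\mapsto\log\|v\|_t$ is $1$-Lipschitz \cite{For02}. Let $N(t,X)$ be the operator norm of the parallel transport $W_X\to W_{g_tX}$. Its almost sure exponential growth rate is $\theta$. We have $\theta<1$ by \cite{For02} and $\theta>0$ by \cite{Fil17}.

The bundle $W$ is invariant under the Hodge star \cite{Fil16}, so the Hodge norm defines a section $o\colon\cM\to\cY$. We give the fibres of $\cY$ curvature $-1$, and $\nu$ is the product of $\mu$ with their area. For $Z\in\cY$ above $X$, let $D(Z)$ be the distance from $Z$ to $o(X)$. The function $D$ is $K$-invariant and
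\[
D(g_t\,o(X))=2\log N(t,X).
\]
Along a Teichm\"uller disc we identify the fibres by parallel transport. Then $o$ is the period map of $W$. It is conformal, and its derivative at $X$ has norm $b(X)\le1$. The Kontsevich--Forni formula \cite{For02,FMZ14} states that
\begin{equation}\label{eq:KF}
\int_\cM b^2\,d\mu=\theta .
\end{equation}

\subsection{The bottom of the spectrum}

\begin{lem}\label{lem:lambda}
We have $0<\lambda_0\le\theta/4$.
\end{lem}

\begin{proof}
By conformality, $|\nabla D|=b$ wherever $D>0$. For $\phi=F\circ D$, formula \eqref{eq:KF} gives
\[
\frac{\int|\nabla\phi|^2\,d\nu}{\int\phi^2\,d\nu}
=\theta\,\frac{\int_0^\infty F'(r)^2\sinh r\,dr}{\int_0^\infty F(r)^2\sinh r\,dr}.
\]
The infimum of the last quotient is $1/4$, the bottom of the spectrum of the hyperbolic plane. This proves the upper bound.

The radial function $2\log\cosh(r/2)$ has Laplacian $1$. Hence $\psi=2\log\cosh(D/2)$ satisfies $\Delta\psi=b^2$ and $|\nabla\psi|\le b$. Integrating $\phi^2\Delta\psi$ by parts gives $\|b\phi\|_2\le2\|\nabla\phi\|_2$ for every $\phi$.

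Suppose that $\|\phi_j\|_2=1$ and $\|\nabla\phi_j\|_2\to0$. Let $\Phi_j(X)$ be the $L^2$ norm of $\phi_j$ on the fibre of $X$. Then $\|\Phi_j\|_2=1$ and $\|\nabla\Phi_j\|_2\le\|\nabla\phi_j\|_2$. The Laplacian on $K$-invariant functions in $L^2(\mu)$ has a spectral gap \cite{AG13}, so $\Phi_j\to1$ in $L^2(\mu)$. Thus $\|b\phi_j\|_2^2\to\theta>0$, a contradiction.
\end{proof}

So $0<\kappa<1/2$ and $\kappa(1-\kappa)=\lambda_0$. On $K$-invariant functions on $\cY$ consider the self-adjoint operators
\[
P_tF(Z)=\int_KF(g_tkZ)\,dk .
\]
We identify $K\backslash G$ with the upper half-plane by $Kg_th_s\mapsto s+ie^{-2t}$. On each orbit, $P_t$ is then the mean over hyperbolic circles of radius $2t$.

This mean multiplies an eigenfunction of $-\Delta$ with eigenvalue $a(1-a)$ by the spherical function $\varphi_a(t)=\varphi_{1-a}(t)$. For $a\in[0,1/2]$ this number is positive and decreasing in $a$. The classical estimates are
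\[
\varphi_a(t)\asymp e^{-2at}\quad(0\le a<1/2),\qquad
|\varphi_{1/2+i\tau}(t)|\le\varphi_{1/2}(t)\le C(1+t)e^{-t}.
\]
The spectral theorem therefore gives
\begin{equation}\label{eq:norm}
\|P_t\|_{L^2(\nu)\to L^2(\nu)}\le Ce^{-2\kappa t}.
\end{equation}

\subsection{Boxes and branches}
Let $X_0=(x_0,y_0)$ be a point in a period chart. For small $r>0$ put
\[
\sU=\{u\in E\colon\langle u,y_0\rangle=1,\ |u-x_0|\le r\},\qquad
\sS=\{y\in E\colon\langle x_0,y\rangle=1,\ |y-y_0|\le r\}.
\]
The \emph{box} $\cR$ of centre $X_0$ and radius $r$ is the set of surfaces $(u/\langle u,y\rangle,y)$ with $(u,y)\in\sU\times\sS$. We identify it with $\sU\times\sS$ and write $\frac12\cR$ for the box of half the radius. A box is transverse to the flow. Its \emph{plaques} $\sU\times\{y\}$ are pieces of unstable leaves.

A \emph{branch} $\beta$ from $\cR=\sU\times\sS$ to $\cR'=\sU'\times\sS'$ is a continuous family of forward orbit segments whose initial points fill a set $\sU_\beta\times\sS$ and whose final points fill a set $\sU'\times\sS_\beta$. The compact set $\sU_\beta$ is the \emph{domain} of $\beta$. Parallel transport along all these segments is given by one linear map $A_\beta$, on $E$ and on $V$. The segment starting at $(x,y)$ ends at $(e^tA_\beta x,e^{-t}A_\beta y)$, and its length $t$ depends only on $y$.

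Branches can be concatenated, and we write $\beta\beta'$ for $\beta$ followed by $\beta'$. Let $\|\beta\|$ be the maximum of $N(t,X)$ over the segments of $\beta$.

\begin{lem}\label{lem:branch}
Let $\cK\subseteq\cM$ be compact, and let $\cR,\cR'$ be boxes centred in $\cK$ of radius at most $r$, with $r$ sufficiently small.
\begin{enumerate}
\item A segment from $\frac12\cR$ to $\frac12\cR'$ that spends a sufficiently long time in $\cK$ belongs to a unique branch. If the segment lies in $\cK$, then all segments of that branch stay within distance $O(r)$ of it.
\item If a branch $\beta$ from $\cR$ to $\cR'$ contains a segment of length $t$, then all its segments have length $t+O(r)$, and $\Leb(\sU_\beta)\le Ce^{-nt}$.
\item For each segment of $\beta$, going from $X=(x,y)$ to $(x',y')$ in time $t$, both $N(t,X)$ and the norm of the induced map $y^\perp/\RR y\to y'^\perp/\RR y'$ are comparable to $\|\beta\|$. Here orthogonals are taken in $V$.
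\end{enumerate}
The constants do not depend on the branch.
\end{lem}

\begin{proof}
Item (1) is the usual consequence of hyperbolicity. In the Avila--Gou\"ezel--Yoccoz metric, $g_{-t}$ does not expand unstable leaves and $g_t$ does not expand stable leaves, for $t\ge0$. Both contract by a factor that tends to zero with the time spent in a given compact set \cite{AG13}. We pull back the plaque of $\cR'$ through the end of the segment, which gives $\sU_\beta$. We then flow forward the pieces $\{u\}\times\sS$, $u\in\sU_\beta$, of weak stable leaves.

The same construction gives the assertion about lengths. The map $x\mapsto e^tA_\beta x$ multiplies volumes in $E$ by $e^{nt}$, which completes (2).

The plane $W_X$ maps isomorphically onto both $x^\perp/\RR x$ and $y^\perp/\RR y$, with bounded distortion on each box. Hence two segments of $\beta$ with the same $u$, or with the same $y$, have comparable values of $N$. Any two segments are related by one change of each kind. This gives (3).
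\end{proof}

By ergodicity there are branches between any two small boxes. Since $\theta>0$, they can be chosen with $\|\beta\|$ arbitrarily large. A branch from a box to itself contains a closed geodesic, by Brouwer's theorem applied to the maps $\sU\to\sU_\beta$ and $\sS\to\sS_\beta$.

\section{Continuous eigenvalues of the vertical flow}\label{sec:eigenvalues}

\subsection{A criterion}
An eigenfunction of frequency $\alpha$ is a function that is multiplied by $e^{2\pi i\alpha s}$ along upward vertical segments of length $s$. The following two lemmas are forms of well-known criteria \cite{NR97,AD16}. We include their proofs for completeness.

\begin{lem}\label{lem:necessary}
Suppose that $X=(x,y)\in\cE$ has a minimal vertical flow and that $g_tX$ does not diverge as $t\to+\infty$. Then there is a non-zero integer class $m\in V$ whose component $m^W$ in $W_X$ satisfies $\liminf_{t\to+\infty}\|m^W\|_t=0$.
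\end{lem}

\begin{proof}
Let $f$ be a non-constant continuous eigenfunction, of frequency $\alpha$. By minimality $\alpha\ne0$, and we may assume that $|f|=1$. Let $m\in H^1(X;\ZZ)$ be the homotopy class of $f$.

Choose $t_j\to+\infty$ such that $g_{t_j}X$ converges. Represent a basis of the homology of the limit by loops made of finitely many horizontal and vertical segments avoiding $\Sigma$. These loops persist on $g_{t_j}X$. Seen on $X$, their horizontal segments have length $O(e^{-t_j})$, so the argument of $f$ varies by $o(1)$ along them. It follows that $\|m-\alpha y\|_{t_j}\to0$.

The component of $m$ in $V^\perp$ belongs to a flat lattice and tends to zero along this sequence, so it vanishes. Also $m\neq0$, because $\|y\|_t\to\infty$. Projecting to $W$ gives the result.
\end{proof}

\begin{lem}\label{lem:sufficient}
Suppose that the forward geodesic of $X=(x,y)$ is bounded. Let $m\in V\setminus\RR y$ be an integer class and let $\alpha\in\RR$ satisfy $\sum_{j\ge0}\|m-\alpha y\|_j<\infty$. Then the vertical flow has a continuous eigenfunction of modulus one and frequency $\alpha$, and the class $\alpha y$ is not rational. In particular $X\in\cE$.
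\end{lem}

\begin{proof}
Put $v=m-\alpha y\neq0$. A non-zero rational class cannot tend to zero along a bounded geodesic, so $\alpha y$ is not rational.

Let $\eta_j$ be the harmonic representative of $v$ on $g_jX$. By compactness, its integral over a segment of length at most one on $g_jX$ is $O(\|v\|_j)$. Write $\eta_{j+1}-\eta_j=d\psi_j$, with $\psi_j$ vanishing at a fixed point of $\Sigma$. The diameters of the surfaces $g_jX$ are bounded, so $\sup|\psi_j|\le C\|v\|_j$. Hence $\psi=\sum_j\psi_j$ is continuous.

The integral of $\eta_j$ over a fixed vertical segment tends to zero. So the sum of $\psi$ and a local primitive of $\eta_0$ is constant on vertical segments. The function
\[
f(z)=\exp2\pi i\Big(\psi(z)+\int^z(\eta_0+\alpha\im\omega)\Big)
\]
is well defined because $m$ is an integer class. It is the required eigenfunction.
\end{proof}

\subsection{The upper bound for the dimension}

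\begin{prop}\label{prop:upper}
The Hausdorff codimension of $\cE$ in $\cM$ is at least $\kappa$.
\end{prop}

\begin{proof}
We work in a small relatively compact chart $O$, over which a triangulation by saddle connections persists. We use two observations.

First, let $S_T\subseteq O$, for integers $T\ge1$, be sets whose $ce^{-2T}$-neighbourhoods have measure at most $CTe^{-2aT}$. Covering $S_T$ by balls of radius $ce^{-2T}$ shows that $\limsup S_T$ has codimension at least $a$.

Second, let $X,X'\in O$ be at distance at most $ce^{-2T}$, with $c$ small. The piecewise affine map $X\to X'$ has derivative $\mathrm{Id}+O(ce^{-2T})$. It therefore induces a $2$-bi-Lipschitz map $g_tX\to g_tX'$ for $0\le t\le T$. These two surfaces have comparable systoles and comparable Hodge norms.

We begin with divergent geodesics. By Athreya's recurrence estimate \cite{Ath06} (see also \cite{AAE+21}), for each $\epsilon>0$ there is a compact set $\cK$ such that
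\[
\Leb\{k\in K\colon g_tkX\notin\cK\text{ for all }t\in[0,T]\}\le Ce^{-(1-\epsilon)T},
\]
locally uniformly in $X$. Integrate this bound over $X$ and use the two observations. The surfaces whose forward geodesic avoids a suitable larger compact set then have codimension at least $(1-\epsilon)/2$. Every surface with a divergent geodesic is mapped into this set by some $g_j$, $j\in\ZZ$. So such surfaces have codimension at least $1/2>\kappa$.

Surfaces with a non-minimal vertical flow have a vertical saddle connection, so they have codimension at least one. The same bound holds for the surfaces with $m^W=0$ for some non-zero integer class $m\in V$. Indeed, this condition is never satisfied in rank one, and it defines a proper analytic subset in rank two.

By Lemma~\ref{lem:necessary}, it remains to fix $m$ and a chart $O$ on which $w=m^W$ is bounded away from zero, and to treat the surfaces with $\liminf\|w\|_t=0$. Such a surface belongs to
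\[
S_T=\Big\{X\in O\colon\|w\|_T\le e\min_{0\le t\le T}\|w\|_t\Big\}
\]
for infinitely many integers $T$. Moving $X$ by $ce^{-2T}$ changes $w$ by a class whose norm up to time $T$ is $O(ce^{-T})$, while $\|w\|_t\ge e^{-t}\|w\|_0$. Hence, for small $c$, all points of the $ce^{-2T}$-neighbourhood $S_T'$ of $S_T$ satisfy
\[
\|w\|_T\le C\min_{0\le t\le T}\|w\|_t .
\]

Identify the fibre of $\cY$ over $X$ with the upper half-plane, so that $o(X)=i$ and the squared length of $w$ for the norm $\zeta$ is $\|w\|_0^2/\im\zeta$. The path $\zeta(t)=g_{-t}\,o(g_tX)$ has hyperbolic speed at most $2$. If $X\in S'_T$, then $\im\zeta(t)\le C\im\zeta(T)$ for $t\le T$, and so $|\re\zeta(T)|\le CT\im\zeta(T)$. Thus the unit ball about $\zeta(T)$ lies in
\[
Q_T(X)=\{\zeta\colon|\re\zeta|\le CT\im\zeta,\ |\log\im\zeta|\le2T+1\},
\]
a region of area $O(T^2)$.

Let $Q_T\subseteq\cY$ be the $K$-saturation of the union of these regions. A small rotation of $X$ changes neither $W$, nor $w$, nor the Hodge norm. Hence $\nu(Q_T)=O(T^2)$. With $\cB=\{D\le1\}$, estimate \eqref{eq:norm} gives
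\[
c\,\mu(S_T')\le\nu(Q_T\cap g_{-T}\cB)=\int_{Q_T}P_T1_\cB\,d\nu\le CTe^{-2\kappa T}.
\]
The first observation finishes the proof.
\end{proof}

\section{Geodesics with bounded cocycle}\label{sec:bounded}

\subsection{A large compact set}
Item (b) below says that there are many geodesics with bounded cocycle. Item (c) says that no horocycle carries too many of them. Both are needed, because the flow expands horocycles faster than the other unstable directions.

\begin{prop}\label{prop:Lambda}
For every small $\epsilon>0$ there exist a compact set $\Lambda\subseteq\cM$ with $g_t\Lambda\subseteq\Lambda$ for $t\ge0$, a neighbourhood $\cN$ of $\Lambda$ and an integer $q\ge2$ such that:
\begin{enumerate}
\item[(a)] $N(t,X)$ is bounded for $X\in\Lambda$ and $t\ge0$;
\item[(b)] $\mu\{h_sX\colon X\in\Lambda,\ |s|\le\eta\}\ge c\,\eta^{\kappa+\epsilon}$ for all $0<\eta\le1$;
\item[(c)] for every $X\in\cM$, the set $\{s\colon h_sX\in\cN\}$ meets at most $q^{1-\kappa+\epsilon}$ of the intervals $[j/q,(j+1)/q]$, $0\le j<q$.
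\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: definition of $\Lambda$.}
Put $a=\kappa+\epsilon/2<1/2$ and fix $a'\in(\kappa,a)$. Choose a test function $\phi$ with $|\phi|\le1$ whose Rayleigh quotient is less than $a'(1-a')$, and let $\cC$ be its support. The spectral measure of $\phi$ charges $[\lambda_0,a'(1-a'))$, so
\[
\int_\cC P_t1_\cC\,d\nu\ge\int\phi\,P_t\phi\,d\nu\ge ce^{-2a't}-C(1+t)e^{-t}.
\]
Fix a large $t$ and put $\rho=e^{-2at}$. The left side is then greater than $2\rho\,\nu(\cC)$. Consequently
\begin{equation}\label{eq:edges}
\int_\cG P_t1_\cG\,d\nu>2\rho\,\nu(\cG)
\end{equation}
for every compact $K$-invariant set $\cG\subseteq\cC$ such that $\nu(\cC\setminus\cG)$ is small enough. We will choose $\cG$ in Step 3.

Let $B_R$ be the set of $g\in G$ such that $Kg$ is within distance $R$ of $K$. For a constant $R$ to be specified, independent of $\cG$, define
\[
\tilde\Lambda=\{Z\in\cY\colon g_\tau Z\in B_R\cG\text{ for all }\tau\ge0\}.
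\]
Let $\Lambda$ be the projection of $\tilde\Lambda$ to $\cM$. The function $D$ is bounded on $B_R\cC$, so (a) holds with a bound independent of $\cG$.

\emph{Step 2: proof of (b).}
Put $\cG_0=\cG$ and $\cG_{j+1}=\{Z\in\cG_j\colon P_t1_{\cG_j}(Z)\ge\rho\}$. By self-adjointness, passing from $\cG_j$ to $\cG_{j+1}$ decreases $\int_{\cG_j}P_t1_{\cG_j}\,d\nu$ by at most $2\rho\,\nu(\cG_j\setminus\cG_{j+1})$. By \eqref{eq:edges}, the set $\cG'=\bigcap_j\cG_j$ has positive measure. It satisfies $P_t1_{\cG'}\ge\rho$ at each of its points.

Fix $Z\in\cG'$, and let $S$ be the subset $\{Kg\colon gZ\in\cG'\}$ of the upper half-plane. For each $z\in S$, a proportion at least $\rho$ of the circle of radius $2t$ about $z$ lies in $S$. Let $\delta=(1-2a)/2$. Apply Markov's inequality to the eigenfunction $(\im z')^{1/2}$. The points $z'$ of this circle with $\im z'>e^{-2\delta t}\im z$ then make up a proportion at most
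\[
e^{\delta t}\varphi_{1/2}(t)\le\rho/2,
\]
since $t$ is large.

Define a random sequence in $S$ as follows. Start at $z_0=i$. Choose $z_{k+1}$ uniformly among the points of $S$ on the circle of radius $2t$ about $z_k$ that satisfy $\im z_{k+1}\le e^{-2\delta t}\im z_k$. We have $|z_{k+1}-z_k|\le e^{2t}\im z_k$. So $z_k$ converges to a real number $s$, and
\[
|z_k-s|\le2e^{2t}\im z_k .
\]
For $0<\eta\le1$, consider the last index $k$ such that $\im z_k\ge\eta$. It satisfies
\[
k\le k(\eta)=\frac{\log(1/\eta)}{2\delta t},
\]
and $z_k$ is within a hyperbolic distance $R$ of $s+i\eta$, where $R$ depends only on $t$. With this choice of $R$ we obtain $h_sZ\in\tilde\Lambda$.

Let $I$ be an interval of length $\eta$ and centre $s_0$, and let $\Pi(z)=\im z/|z-s_0|^2$. If $s\in I$, then $\Pi(z_k)\ge c/\eta$ for some $k\le k(\eta)$. The function $\Pi^{1-a}$ is an eigenfunction with eigenvalue $a(1-a)$. Each transition has density at most $2/\rho$ with respect to the uniform measure on the circle. Hence
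\[
\mathbb E\,\Pi(z_k)^{1-a}\le\big(2\varphi_a(t)/\rho\big)^k\le C_a^k,
\]
where $C_a\geq 2$ does not depend on $t$. If $t$ was chosen large enough, it follows that
\[
\mathbb P(s\in I)\le C\eta^{1-a}\sum_{k\le k(\eta)}C_a^k\le C\eta^{1-\kappa-\epsilon}.
\]
Thus the $\eta$-neighbourhood of $\{s\colon|s|\le2e^{2t},\ h_sZ\in\tilde\Lambda\}$ has length at least $c\eta^{\kappa+\epsilon}$. Integrating over $Z\in\cG'$ and using the invariance of $\nu$ gives
\[
\nu\{h_sZ\colon Z\in\tilde\Lambda,\ |s|\le\eta\}\ge c\eta^{\kappa+\epsilon}.
\]
The fibres of this set have bounded area, so (b) follows.

\emph{Step 3: choice of $\cG$ and proof of (c).}
Write $q=e^{2\ell}$, and let $X\in\cM$ satisfy $h_{s_0}X\in\Lambda$ for some $s_0\in[0,1]$. Lift $X$ to a point $Z$ with $h_{s_0}Z\in\tilde\Lambda$. Then $Z\in B_{R+1}Z_0$ for some $Z_0\in\cG$. By (a), whenever $s\in[0,1]$ and $h_sX\in\Lambda$, the point $g_\ell h_sZ$ lies in a compact set that is independent of $X$, $q$ and $\cG$.

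The corresponding point $s+i/q$ of the half-plane is within a bounded distance of the circle of radius $2\ell$ about the point representing $Z_0$. This circle has length comparable to $q$. So there is a compact $K$-invariant set $\cC'$, independent of $X$, $q$ and $\cG$, with the following property. Each interval $[j/q,(j+1)/q]$ containing such an $s$ accounts for an arc of unit length of the circle whose points lie in $\cC'$, and these arcs have bounded overlap. The number of such intervals is therefore at most
\[
Cq\,P_\ell1_{\cC'}(Z_0).
\]
By \eqref{eq:norm} and Chebyshev's inequality,
\[
\nu\{P_\ell1_{\cC'}>q^{-\kappa+\epsilon/2}\}\le Cq^{-\epsilon}.
\]
For a large integer $q$ we can thus choose $\cG$ disjoint from this set and satisfying \eqref{eq:edges}. This gives (c) with $\Lambda$ in place of $\cN$. Since $\Lambda$ and the intervals are compact, the same bound holds for a sufficiently small neighbourhood $\cN$ of $\Lambda$.
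\end{proof}

\subsection{A closed geodesic of Salem type}
For Teichm\"uller curves the next lemma is contained in \cite{AD16}. The reduction to rank one uses McMullen's construction of invariant loci by real multiplication \cite{McM03}.

\begin{lem}\label{lem:salem}
There is a closed geodesic in $\cM$ whose monodromy on $W$ is elliptic of infinite order.
\end{lem}

\begin{proof}
Assume first that $\cM$ has rank one, and take $\Lambda$ from Proposition~\ref{prop:Lambda}. Bowen balls of length $T$ and small radius centred in $\Lambda$ have measure $O(e^{-nT})$. Item (b), with $\eta$ a small multiple of $e^{-2T}$, shows that the flow on $\Lambda$ has topological entropy at least $n-2\kappa-2\epsilon$. So $\Lambda$ carries an ergodic measure of entropy greater than $n-2$.

Fix a line in $p(E)$. In a chart, the surfaces for which $p(x)$ spans this line meet each unstable plaque in a translate of $\ker p$. This kernel has dimension $n-2$ and is expanded at rate $e^t$. The points of $\Lambda$ with this property are thus covered by $O(e^{(n-2)T})$ Bowen balls of length $T$. By Katok's entropy formula \cite{Kat80}, they form a null set for our ergodic measure. Reversing time gives the same conclusion for $p(y)$.

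By (a), the measure lifts to an invariant probability measure on the bundle of unimodular frames of $W$. By Poincar\'e recurrence we can find $X=(x,y)\in\Lambda$ and times $t_j\to+\infty$ such that:
\begin{itemize}
\item neither $p(x)$ nor $p(y)$ spans a line defined over $\overline\QQ$;
\item $g_{t_j}X$ lies in a small box centred at $X$ and tends to $X$;
\item the monodromy $A_j$ of the segment $[0,t_j]$ satisfies $B_j=A_j|_W\to\mathrm{Id}$.
\end{itemize}
Put $t_0=0$ and $B_0=\mathrm{Id}$. After passing to a subsequence, every segment $[t_i,t_j]$ with $i<j$ belongs to a branch, whose monodromy on $W$ is $B_jB_i^{-1}$. Letting $j\to\infty$, we see that the closure of the semigroup of monodromies of branches contains each $B_i^{\pm1}$. It therefore contains the closed group $H$ generated by the $B_j$.

For large $j$, the restriction of $A_j$ to $p(E)$ is hyperbolic, and its eigenlines tend to $\RR p(x)$ and $\RR p(y)$. Its Galois conjugate $B_j$ has infinite order, so $H$ is not discrete. If $H\ne\SL(W)$, then $H$ has dimension one or two and preserves a set of one or two complex lines. The matrices $B_j^2$ then have a common eigenline, which is algebraic. By conjugation, the $A_j^2$ have a common algebraic eigenline in the complexification of $p(E)$. It must be spanned by $p(x)$ or $p(y)$, a contradiction.

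Hence $H=\SL(W)$, and some branch from the box to itself has elliptic monodromy on $W$. This branch contains a closed geodesic. The elliptic monodromy has infinite order because its Galois conjugate is hyperbolic.

Assume now that $\cM$ has rank two. The rational symplectic space $V(\QQ)$ is isomorphic to $\QQ(\sqrt2)^2$ with the trace of the determinant form. So $V$ contains a symplectic plane defined over $\QQ(\sqrt2)$ that is orthogonal to its conjugate. Such planes are dense among symplectic planes, because rational points are dense in $\mathrm{Sp}(V)$. Choose $X\in\cM$ for which $\RR x\oplus\RR y$ is one of them.

Consider the endomorphism of $V$ equal to $k\sqrt2$ on $\RR x\oplus\RR y$ and to $-k\sqrt2$ on $W$. For some integer $k\ge1$ it preserves the integer lattice at $X$. This condition defines a closed $G$-invariant subset of $\cM$, on which the two planes are locally constant. The orbit closure of $X$ therefore has rank one, with the same $V$ and $W$, and the first case applies to it.
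\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a small $\epsilon>0$. Let $\Lambda$, $\cN$ and $q=e^{2\ell}$ be given by Proposition~\ref{prop:Lambda}, and let $\cN'$ be a compact neighbourhood of $\Lambda$ contained in the interior of $\cN$. Let $\cR_0=\sU\times\sS$ be a small box centred at a point $X_0=(x_0,y_0)$ of the closed geodesic of Lemma~\ref{lem:salem}. A \emph{loop} is a branch from $\cR_0$ to itself.

A \emph{state} is a pair $(y,m)$ with $y\in\sS$ and $m\in V\setminus\RR y$. We write $|m|_y$ for the distance from $m$ to $\RR y$ in a fixed Euclidean norm. A loop $\beta$ sends $(y,m)$ to the state
\[
(y',m')=(e^{-t}A_\beta y,\ A_\beta m),
\]
where $t$ is the length of its segments that start in the plaque of $y$.

\subsection{Two families of loops}

\begin{lem}\label{lem:long}
There is a constant $C_1$ such that, for every large $L$, there is a finite family $\cF$ of at least $e^{(n-2\kappa-3\epsilon)L}$ loops with pairwise disjoint domains and the following properties. Each $\beta\in\cF$ satisfies $\|\beta\|\le C_1$. Each of its segments has length between $L-C_1$ and $L+C_1$, and lies in $\cN'$ except during its first and last $C_1$ units of time.
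\end{lem}

\begin{proof}
Fix a small $r>0$ and put $\Lambda_L=\{h_sX\colon X\in\Lambda,\ |s|\le re^{-2L}\}$. By Proposition~\ref{prop:Lambda}, we have $\mu(\Lambda_L)\ge ce^{-2(\kappa+\epsilon)L}$. Up to time $L$, the geodesics starting in $\Lambda_L$ stay within $O(r)$ of $\Lambda$ and have uniformly bounded cocycle on $W$.

Cover this $O(r)$-neighbourhood by finitely many sets $\bigcup_{|t|<r}g_t(\frac12\cR_i)$, where the $\cR_i$ are boxes of radius $r$. For some pair $(i,i')$, a fixed proportion of $\Lambda_L$ lies in the set of index $i$ and is mapped by $g_L$ into the set of index $i'$. By Lemma~\ref{lem:branch}, the resulting segments from $\frac12\cR_i$ to $\frac12\cR_{i'}$ belong to branches of bounded norm. All segments of these branches have length $L+O(r)$ and lie in $\cN'$.

The domains of these branches cover a set of measure at least $ce^{-2(\kappa+\epsilon)L}$, and each has measure $O(e^{-nL})$. So there are at least $ce^{(n-2\kappa-2\epsilon)L}$ of them. An orbit cannot cross $\cR_{i'}$ twice in time $O(r)$, so distinct branches have disjoint domains. It remains to concatenate them with fixed branches from $\cR_0$ to $\cR_i$ and from $\cR_{i'}$ to $\cR_0$.
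\end{proof}

\begin{lem}\label{lem:short}
For every $M>0$ there is a finite family $\cT$ of loops with the following property. For each state $(y,m)$ with $\langle m,y\rangle=0$, some loop of $\cT$ sends it to a state with $|m'|_{y'}<|m|_y/M$.
\end{lem}

\begin{proof}
The conclusion is an open condition on the state. Up to rescaling $m$ and adding multiples of $y$ to it, the states under consideration form a compact set. It is thus enough to find a loop for one state.

After adding a multiple of $y$ we may assume that $\langle x_0,m\rangle=0$. Then $m=cx_0+w$ with $c\in\RR$ and $w\in W_{X_0}$. Moreover $w\ne0$, since $\langle m,y\rangle=0$ and $\langle x_0,y\rangle=1$.

Let $\tau$ be the loop containing a long multiple of the closed geodesic through $X_0$. Its monodromy contracts $x_0$ and acts on $W_{X_0}$ by an elliptic element $B$ of infinite order. So $\tau^k$ sends $(y,m)$ to
\[
(y_0+o(1),\ B^kw+o(1))\qquad\text{as }k\to\infty .
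\]
The vectors $B^kw$ accumulate on a whole ellipse.

Let $\gamma$ be a loop of very large norm. The map that it induces on $y_0^\perp/\RR y_0\cong W_{X_0}$ preserves area and has very large norm, by Lemma~\ref{lem:branch}(3). It therefore contracts some point of the ellipse as strongly as we wish. The loop $\tau^k\gamma$ has the required property for a suitable $k$.
\end{proof}

\subsection{A Cantor set of surfaces with eigenfunctions}
On states with $\langle m,y\rangle=0$, the loops of $\cF$ multiply $|m|_y$ by at most a constant independent of $L$. Apply Lemma~\ref{lem:short} with $M$ equal to four times this constant. We obtain a family $\cT$ and a constant $C_2$, both independent of $L$, with two properties.

First, each loop $\sigma\beta$ with $\sigma\in\cT$ and $\beta\in\cF$ has norm at most $C_2$. Its segments have length between $L-C_2$ and $L+C_2$, and lie in $\cN'$ except during their first and last $C_2$ units of time.

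Second, for each state with $\langle m,y\rangle=0$ there is $\sigma\in\cT$ such that, for \emph{every} $\beta\in\cF$, the image of the state under $\sigma\beta$ satisfies
\begin{equation}\label{eq:contract}
\frac1{C_2}<\frac{|m'|_{y'}}{|m|_y}<\frac12 .
\end{equation}
The lower bound holds because the induced maps preserve area and have bounded norm.

We now fix $L$ large. Since $\cF$ is finite, compactness gives $\eta>0$ such that the second property holds for all states with
\[
|\langle m,y\rangle|\le\eta\,|m|_y .
\]
We call these states \emph{admissible}, and we choose one such $\sigma$ for each of them. We have $\langle m',y'\rangle=e^{-t}\langle m,y\rangle$ and $e^t\ge e^{L-C_2}\ge C_2$. By \eqref{eq:contract}, the state $(y',m')$ is again admissible.

Fix any $y\in\sS$. The vectors $m$ for which $(y,m)$ is admissible form a cone with non-empty interior, so we may choose an \emph{integer} class $m$ among them. Each sequence $(\beta_j)_{j\ge1}$ in $\cF$ now determines a sequence of loops
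\[
\sigma_1\beta_1,\ \sigma_2\beta_2,\ \dots
\]
and a sequence of admissible states $(y^{(j)},m^{(j)})$ starting from $(y,m)$. Here $\sigma_j$ is the loop chosen for the state of index $j-1$, so it depends only on $\beta_1,\dots,\beta_{j-1}$.

The domains of the products $\sigma_1\beta_1\cdots\sigma_j\beta_j$ are non-empty, compact and nested. For each $j$ they are pairwise disjoint. Let $\sC$ be the compact set of points of the plaque $\sU\times\{y\}$ that follow one of these infinite sequences. The coding map from $\sC$ to the space of sequences $(\beta_j)$ is continuous and onto. Let $\varrho$ be a probability measure on $\sC$ that projects to the uniform Bernoulli measure.

\begin{lem}\label{lem:inE}
Every $X\in\sC$ has a bounded forward geodesic and belongs to $\cE$.
\end{lem}

\begin{proof}
The geodesic is bounded because only finitely many loops are used. Write $X=(x,y)$, and put $\alpha=\langle x,m\rangle$ and $v=m-\alpha y$, so that $\langle x,v\rangle=0$. Let $t_j$ be the time at which the loop $\sigma_j\beta_j$ ends, and write $g_{t_j}X=(x^{(j)},y^{(j)})$.

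The transport of $v$ to this point is orthogonal to $x^{(j)}$ and congruent to $m^{(j)}$ modulo $y^{(j)}$. By \eqref{eq:contract},
\[
\|v\|_{t_j}\le C|m^{(j)}|_{y^{(j)}}\le C2^{-j}.
\]
The times $t_j$ have bounded gaps, so Lemma~\ref{lem:sufficient} applies.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

\begin{lem}\label{lem:dimension}
If $L$ is large enough, then
\[
\dim_H\sC\ge\frac{n-2\kappa-4\epsilon}{1+2\epsilon}-(1-\kappa+2\epsilon).
\]
\end{lem}

\begin{proof}
Let $T$ be large and put $T'=2T/(1+2\epsilon)$. Constants may depend on $L$ but not on $T$. Fix $X_1=(x_1,y)\in\sC$, and let $\cB$ be the set of $X=(x,y)\in\sC$ with $|x-x_1|\le e^{-2T}$. We bound $\varrho(\cB)$ by comparing the points of $\cB$ with the horocycle through $X_1$.

For $X\in\cB$ put
\[
s=\langle x_1,x\rangle,\qquad\xi=x_1+sy-x .
\]
Then $s$ and $\xi$ are $O(e^{-2T})$, and $h_sX_1=(x+\xi,y)$. Moreover $\langle x,\xi\rangle=\langle\xi,y\rangle=0$, so $p(\xi)\in W_X$.

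After $j$ loops along the geodesic of $X$, the class $p(\xi)$ has grown by a factor at most $C_2^j$. Parallel transport is trivial on $\ker p$, so $\xi$ has grown by a factor at most $C\sum_{i\le j}C_2^i$. For large $L$, the growth of $\xi$ up to time $t$ is therefore at most $Ce^{\epsilon t}$. In period coordinates, $g_th_sX_1$ differs from $g_tX$ by the transport of $e^t\xi$. Hence
\begin{equation}\label{eq:close}
\operatorname{dist}(g_th_sX_1,\,g_tX)\le Ce^{(1+\epsilon)t-2T}=o(1)\qquad\text{for }0\le t\le T'.
\end{equation}

We next count the possible values of $s$. Let $k=\lfloor(T'-T)/\ell\rfloor$. The \emph{label} of $X$ consists of the integer part of $e^{2T}s$ and the first $k$ digits $d_1,\dots,d_k$ of its fractional part in base $q$. The integer part takes $O(1)$ values.

At time $t=T+i\ell$ we have $g_th_sX_1=h_uX'$, where $u=0.d_{i+1}d_{i+2}\dots$ and $X'$ depends only on the integer part and on $d_1,\dots,d_i$. If $g_tX\in\cN'$, then $h_uX'\in\cN$ by \eqref{eq:close}. In that case Proposition~\ref{prop:Lambda}(c) leaves at most $q^{1-\kappa+\epsilon}$ choices for $d_{i+1}$.

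For large $T$, we have $g_tX\in\cN'$ for all but $\epsilon'k$ of the indices $i<k$, where $\epsilon'\to0$ as $L\to\infty$. So, for large $L$, the number of labels is at most
\begin{equation}\label{eq:labels}
C\sum_{j\le\epsilon'k}\binom kj\,q^{j}\,q^{(1-\kappa+\epsilon)k}
\le Cq^{(1-\kappa+2\epsilon)k}\le Ce^{2(1-\kappa+2\epsilon)T}.
\end{equation}

Finally, let $X$ and $\bar X$ be points of $\cB$ with the same label, so that $|s-\bar s|\le qe^{-2T'}$. Suppose that their codings have exactly $j$ initial symbols in common and that $t_j\le T'$. Let $A$ be the monodromy of these $j$ loops.

At time $t_j$ the two points lie in one plaque of $\cR_0$, in the disjoint domains of two loops $\sigma\beta$ and $\sigma\bar\beta$. So $|e^{t_j}A(x-\bar x)|\ge c$. On the other hand $x-\bar x=(s-\bar s)y-\xi+\bar\xi$, and the estimate used for \eqref{eq:close} gives
\[
|e^{t_j}A(x-\bar x)|\le Ce^{2t_j-2T'}+o(1).
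\]
Thus $t_j\ge T'-C$. All points with a given label therefore share at least $(T'-C)/(L+C_2)$ initial symbols. By Lemma~\ref{lem:long}, for large $L$ their total mass is at most $Ce^{-(n-2\kappa-4\epsilon)T'}$. Together with \eqref{eq:labels}, this yields
\[
\varrho(\cB)\le C\exp\big(2(1-\kappa+2\epsilon)T-(n-2\kappa-4\epsilon)T'\big).
\]
The mass distribution principle gives the result.
\end{proof}

Let $O$ be a non-empty open subset of an unstable leaf. Choose a box whose central plaque lies in $O$, and a branch from this box to $\cR_0$. Some $g_t$ then maps part of $O$ affinely onto a plaque $\sU\times\{y\}$. Membership in $\cE$ and boundedness of the forward geodesic are both invariant under $g_t$. We apply Lemmas~\ref{lem:inE} and~\ref{lem:dimension} and let $\epsilon\to0$. The surfaces of $\cE\cap O$ with a bounded forward geodesic thus have dimension at least $n-1-\kappa$. This is the last assertion of the theorem.

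Locally, $\cM$ is the product of an unstable plaque and an $n$-dimensional transversal. Marstrand's slicing inequality \cite[Chapter 7]{Fal03} therefore gives $\dim_H\cE\ge2n-1-\kappa$. Proposition~\ref{prop:upper} gives the reverse inequality, and Lemma~\ref{lem:lambda} gives the bounds on $\lambda_0$. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:veech}]
The closed orbit $\cM$ of the surface has effective genus two, and $n=2$. The set $\cE$ is invariant under lower triangular matrices. So it is locally the product of $\RR^2$ with the set of directions that have a non-constant continuous eigenfunction. By Theorem~\ref{thm:main}, these directions have dimension $1-\kappa$.

On a Veech surface, every measurable eigenfunction in a minimal direction agrees almost everywhere with a continuous one \cite{AD16}. Only countably many directions are not minimal, so the result follows.
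\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iet}]
We use the suspension construction and the Rauzy--Veech induction of \cite{Vee82,BL09}. For a generalized permutation we replace each suspension by its orientation double cover. The suspensions fill an open subset of an orbit closure $\cM$ of effective genus two.

For permutations, $\theta$ is $1/3$ or $1/2$, and it is $1/3$ for $(4\,3\,2\,1)$. The generalized permutations in the statement belong to
\[
\cQ(1,-1^5),\quad\cQ(1^2,-1^2),\quad\cQ(3,-1^3)\quad\text{or}\quad\cQ(5,-1).
\]
For these $n=4$ and $\ker p=0$, and $\theta$ is $1/3$, $1/3$, $1/5$ and $1/7$ respectively \cite{Bai07,CM14}.

The suspension data $\tau$ form an open cone in a vector space of dimension $n$, and the row vector of heights $h(\tau)$ is linear in $\tau$. Fixing $\tau$ and the area and varying the lengths gives an open subset of an unstable leaf.

As in \cite{AEM26}, let $c_\pi$ be the vector equal to $1$ on the duplicate letters of the top row, to $-1$ on those of the bottom row, and to $0$ on the other letters. It is the coboundary of a function that is constant on each of the two intervals. Let $H$ be the span of $c_\pi$ and the vectors $h(\tau)$. It is invariant under the matrix $M_\gamma$ of every cycle $\gamma$ at $\pi$ in the Rauzy diagram.

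The vector $e=(1,\dots,1)$ lies in $H$. For permutations this is the hypothesis. For our generalized permutations, $h(\tau)\in\RR c_\pi$ forces all absolute periods of $y$ to vanish, and hence $\tau=0$. So $\dim H=5$.

Take a typical suspension, with datum $\tau$. By recurrence, the induction follows arbitrarily long cycles $\gamma$ at $\pi$ after which the new datum $\tau'$ is projectively close to $\tau$. We have $h(\tau')=h(\tau)M_\gamma$. These cycles contain more and more copies of a fixed walk with a positive matrix, so $eM_\gamma$ and $h(\tau)M_\gamma$ become projectively close. Hence, for some cycle $\gamma$,
\[
eM_\gamma\in h(\tau'')+\RR c_\pi
\]
for a suspension datum $\tau''$.

The normalized length vectors whose induction begins with $\gamma$ form a non-empty open set. For each of them, the return times to the induced section are $eM_\gamma$. They are cohomologous to the heights $h(\tau'')$. The suspensions with datum $\tau''$ identify this open set with an open subset of an unstable leaf, on which the absolute class $y$ is rational.

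On a subset of codimension at most $\kappa$, the proof of Theorem~\ref{thm:main} gives a bounded geodesic, and hence unique ergodicity. It also gives a continuous eigenfunction, whose frequency $\alpha$ is irrational by Lemma~\ref{lem:sufficient}. Restrict this function to the induced section and correct it by the coboundary. Then extend it along the towers over that section, multiplying by $e^{2\pi i\alpha}$ at each floor. The result is an eigenfunction of the original map that is uniformly continuous on each of the finitely many floors. It is therefore continuous on the natural symbolic coding.

Finally, $\kappa\le\frac12(1-\sqrt{1-\theta})$. This is less than $0.147$ for $\theta\le1/2$ and less than $0.092$ for $\theta\le1/3$.
\end{proof}

\end{document}
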